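\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Auxiliary space Monte Carlo]{Uniform multigrid Monte Carlo for non-Gaussian gradient fields on lattices and on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The auxiliary space technique is carried over from linear solvers to Gibbs samplers and applied to three non-Gaussian models with uniformly convex potentials: a scalar gradient field on a lattice box, a vector field with a curl energy on a lattice torus, and a gradient field on an arbitrary weighted graph. For the first two, multigrid Monte Carlo with randomly ordered levels contracts relative entropy at a rate per cycle that is independent of the lattice size and of the mass. For the third, we construct a local multilevel system of search directions from the graph alone and obtain a sampler that runs in nearly linear time.
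\end{abstract}
\maketitle

\section{Introduction}
Multigrid Monte Carlo (MGMC) was proposed by Goodman and Sokal \cite{GS89} as a cure for critical slowing down. Besides single sites, it resamples the amplitudes of coarse grid basis functions. A basic test case is the gradient field
\begin{equation}\label{model}
\pi(dx)\propto e^{-U(x)}\,dx,\qquad U(x)=\sum_{e}V_e(x_{e^+}-x_{e^-}),\qquad w_e\le V_e''\le\kappa w_e,
\end{equation}
where $e=\{e^+,e^-\}$ runs over the edges of a graph with weights $w_e>0$. On a lattice this is the Ginzburg--Landau interface model \cite{FS97}. Single site updates need at least of order $L^2$ sweeps on a box of side $L$; see \cite{CLL22,GG23} for sharp results in special cases.

For quadratic potentials much is known. MGMC is then governed by a linear multigrid iteration and converges independently of the grid \cite{GS89,KMS24}, and on any graph the field can be sampled in nearly linear time \cite{Cheng15} with the tools behind fast Laplacian solvers \cite{ST14}. Both arguments use linearity. MGMC has long been applied to non-Gaussian targets \cite{GS89,LS00} and studied heuristically \cite{GP92}, but we know of no proof that it removes critical slowing down for a non-Gaussian massless field. Nor do we know of a nearly linear time sampler for \eqref{model} on general graphs. The bounds we are aware of for general log-concave samplers cost a power of the dimension $n$ in gradient evaluations even after ideal preconditioning, for instance $n^{1/2}$ in \cite{AC24} and $n^{1/3}$, at low accuracy, in \cite{SL19}.

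The auxiliary space method \cite{N91,Xu96} preconditions an operator by representing each vector, with controlled energy, in another space where the problem is easier. Fu \cite{Fu21} used it for hybridizable discontinuous Galerkin schemes. His bounds are uniform in the coefficient of a low order term, and in the fourth order case they come from an auxiliary space that is larger than the original one. These two features are the starting point of this paper.

In this work we show that such a representation also controls the relative entropy of a Gibbs sampler for a non-Gaussian measure (Theorem~\ref{thm:main}), and we use this to resolve both problems above for uniformly convex potentials. On lattices, each MGMC cycle reduces the relative entropy by a factor $e^{-c/\kappa}$, where $c>0$ depends only on the space dimension (Theorems~\ref{thm:box} and \ref{thm:curl}). On an arbitrary graph with $m$ edges, we sample from \eqref{model} to total variation distance $\varepsilon$ in expected time
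\[
O\big(m(\Lambda^9+\kappa^{3/2}\Lambda^5)\big),
\]
all preprocessing included (Theorem~\ref{thm:time}). Here $\Lambda$ is logarithmic in $m$, $\kappa$, $1/\varepsilon$, the ratio of the weights and the initial energy.

The closest earlier result is due to Ascolani, Lavenant and Zanella \cite{ALZ24}. They proved entropy contraction for the Gibbs sampler on complementary coordinate blocks, using triangular transport maps. We follow their idea of comparing a Gibbs update with a partial transport. To allow overlapping, redundant subspaces we use the Brenier map and a determinant inequality in the manner of Barthe \cite{Barthe98}. Overlapping blocks for Gaussian measures are treated in \cite{CS24}, and the analogous rate for linear systems is in \cite{GO12}. On a box, a fast sampler different from MGMC could also be obtained from \cite{ALZ24} by changing to a local wavelet basis. No such basis is at hand on a general graph, and our main construction is a redundant substitute for it. It draws on random elimination orders \cite{KS16}, on harmonic coordinates as in \cite{SRS18}, and on the bit tests of group testing \cite{CM05}.

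Our theory needs two-sided bounds on the Hessian, so it does not cover double well or compact spin models. It also treats a random order of the updates and not the fixed order of a V- or W-cycle.

Section~\ref{sec:theory} contains the abstract theory, and Section~\ref{sec:models} applies it to the three models. Running times are derived in Section~\ref{sec:cost}. Section~\ref{sec:conclusion} concludes.

\section{The auxiliary space theory for Gibbs samplers}\label{sec:theory}
Let $A$ be a symmetric positive definite $n\times n$ matrix, with inner product $(u,v)_A=u^tAv$ and norm $\|\cdot\|_A$. Let $\pi\propto e^{-U}$ be a probability density on $\R^n$, where $U\in C^2$ and
\begin{equation}\label{hess}
A\preceq\nabla^2U(x)\preceq\kappa A\qquad\forall x\in\R^n.
\end{equation}
Let $\mathcal V_1,\dots,\mathcal V_M$ be subspaces of $\R^n$ with $A$-orthogonal projections $P_1,\dots,P_M$. The Markov kernel $K_i$ replaces $x$ by a draw from $\pi$ conditioned on $x+\mathcal V_i$. The sampler to be studied is
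\[
K=\frac1M\sum_{i=1}^MK_i .
\]
We write $\KL(\mu|\pi)=\int\log\frac{d\mu}{d\pi}\,d\mu$ for the relative entropy. The rate of $K$ will be governed by the smallest eigenvalue of the additive Schwarz operator $\sum_iP_i$, that is, by a constant $\lambda>0$ with
\begin{equation}\label{lambda}
\sum_{i=1}^M\|P_iv\|_A^2\ge\lambda\|v\|_A^2\qquad\forall v\in\R^n.
\end{equation}
The following form of the fictitious space lemma \cite{N91,Xu96} provides such a constant.

\begin{lemma}[Auxiliary spaces]\label{lem:asp}
Let $\mathcal X$ be a vector space with a seminorm $\|\cdot\|_0$ and subspaces $\mathcal X_1,\dots,\mathcal X_M$. Let $\Pi:\mathcal X\to\R^n$ be linear with $\|\Pi y\|_A^2\le\beta_1\|y\|_0^2$. Suppose that every $v\in\R^n$ can be written as
\[
v=\Pi\sum_iy_i,\qquad y_i\in\mathcal X_i,\qquad\sum_i\|y_i\|_0^2\le\beta_0\|v\|_A^2.
\]
Then the spaces $\mathcal V_i=\Pi\mathcal X_i$ satisfy \eqref{lambda} with $\lambda=(\beta_0\beta_1)^{-1}$.
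\end{lemma}
\begin{proof}
We have $\|v\|_A^2=\sum_i(P_iv,\Pi y_i)_A\le(\sum_i\|P_iv\|_A^2)^{1/2}(\beta_0\beta_1)^{1/2}\|v\|_A$.
\end{proof}

We also need a variant of the determinant inequality used in \cite{Barthe98}.

\begin{lemma}[A determinant inequality]\label{lem:det}
Let $X$ and $E$ be symmetric, with $X\succ0$ and $0\preceq E\preceq I$. Then $\det(I+E(X-I))>0$ and
\[
\log\det(I+E(X-I))\ge\tr(E\log X).
\]
\end{lemma}
\begin{proof}
The determinant equals that of $Y=I-E+E^{1/2}XE^{1/2}$. Let $e_k$ be an orthonormal eigenbasis of $Y$ and put $a_k=E^{1/2}e_k$, so that $|a_k|\le1$. The $k$-th eigenvalue of $Y$ is $(1-|a_k|^2)+a_k^tXa_k$. Expanding $a_k$ in eigenvectors of $X$ displays it as a convex combination of $1$ and the eigenvalues of $X$. Hence it is positive, and by concavity its logarithm is at least $a_k^t(\log X)a_k$. Sum over $k$.
\end{proof}

\begin{theorem}[Entropy contraction]\label{thm:main}
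Assume \eqref{hess} and \eqref{lambda}. Then every probability measure $\mu$ with $\KL(\mu|\pi)<\infty$ satisfies
\begin{equation}\label{contraction}
\KL(\mu K|\pi)\le\frac1M\sum_{i=1}^M\KL(\mu K_i|\pi)\le\Big(1-\frac{\lambda}{\kappa M}\Big)\KL(\mu|\pi).
\end{equation}
\end{theorem}
\begin{proof}
The first inequality is the convexity of relative entropy. For the second, put $\theta=\lambda/(\kappa M)$.

\emph{Step 1: normalization.}
The matrices $C_i=P_iA^{-1}$ are symmetric and satisfy $0\preceq C_i\preceq A^{-1}$ and $C_iAC_i=C_i$. Condition \eqref{lambda} says that $B:=M^{-1}\sum_iC_i\succeq\kappa\theta A^{-1}$. The theorem is invariant under linear changes of variables, and the substitution $x=B^{1/2}x'$ turns $B$ into the identity. We may thus assume $B=I$. With $E_i=\theta C_i$ we then have
\begin{equation}\label{normal}
A\succeq\kappa\theta I,\qquad0\preceq E_i\preceq I,\qquad\frac1M\sum_iE_i=\theta I,\qquad E_iAE_i=\theta E_i .
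\end{equation}

\emph{Step 2: the transport map.}
We may assume that $d\mu/d\pi$ is smooth and lies between two positive constants. Indeed, truncation and mollification approximate a general $\mu$ by such measures in total variation, with convergence of $\KL(\mu|\pi)$, and each $\KL(\mu K_i|\pi)$ is lower semicontinuous. Let $\rho$ be the Lebesgue density of $\mu$.

Between two positive, locally H\"older continuous probability densities on $\R^n$ there is a transport map that is the gradient of a convex function and a $C^1$ diffeomorphism \cite{Brenier91,CF19}. Let $F(x)=x+w(x)$ be this map from $\mu$ to $\pi$. Then $X=DF$ is symmetric positive definite and $\rho(x)=\pi(F(x))\det X(x)$. Therefore
\begin{equation}\label{MA}
g(x):=\log\frac{\rho(x)}{\pi(x)}=U(x)-U(x+w)+\log\det X .
\end{equation}

\emph{Step 3: partial transports.}
Define $F_i(x)=x+E_iw(x)$. This map is injective. Indeed, suppose $F_i(x)=F_i(y)$ and put $s=w(x)-w(y)$. Then $x-y=-E_is$, and
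\[
(x-y)\cdot(F(x)-F(y))=|E_is|^2-s^tE_is\le0 .
\]
Since $F$ is strictly monotone, $x=y$. The Jacobian $J_i=\det(I+E_i(X-I))$ is positive by Lemma~\ref{lem:det}. So the image $\nu_i$ of $\mu$ under $F_i$ satisfies
\[
\KL(\nu_i|\pi)=\int g_i\,d\mu,\qquad g_i=g+U(x+E_iw)-U(x)-\log J_i .
\]
The negative part of $g_i$ is $\mu$-integrable because $t\log t\ge-1/e$.

The range of $E_i$ lies in $\mathcal V_i$, so $\nu_i$ and $\mu$ have the same image in the quotient $\R^n/\mathcal V_i$. By the chain rule, $\KL(\mu K_i|\pi)$ is the relative entropy of this image with respect to the image of $\pi$. Relative entropy does not increase under a map, and hence
\begin{equation}\label{compare}
\KL(\mu K_i|\pi)\le\int g_i\,d\mu .
\end{equation}

\emph{Step 4: averaging.}
By \eqref{hess} and \eqref{normal},
\begin{align*}
\frac1M\sum_i\big(U(x+E_iw)-U(x)\big)&\le\theta\,\nabla U(x)\cdot w+\frac{\kappa\theta^2}2|w|^2\\
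&\le\theta\Big(\nabla U(x)\cdot w+\frac12\|w\|_A^2\Big)\le\theta\big(U(x+w)-U(x)\big).
\end{align*}
Lemma~\ref{lem:det} and \eqref{normal} give $M^{-1}\sum_i\log J_i\ge\theta\log\det X$. In view of \eqref{MA}, we obtain $M^{-1}\sum_ig_i\le(1-\theta)g$ at every point. Integrating against $\mu$ and using \eqref{compare} proves the theorem.
\end{proof}

\begin{remark}[Sharpness]
Let $\pi$ be Gaussian with precision matrix $A$, and let $\mu$ be its translate by $v$. Then $\KL(\mu K_i|\pi)=\frac12\|v-P_iv\|_A^2$. For $\kappa=1$ and the best $\lambda$, the second inequality in \eqref{contraction} is therefore attained.
\end{remark}

\begin{remark}[Steps of the construction]\label{rk:steps}
For each model, $U$ is a sum of local terms, and we proceed as follows.
\begin{itemize}
\item[\textbf{(i)}] Choose the subspaces, so that an update reduces to draws along lines.
\item[\textbf{(ii)}] Bound the number of terms of $U$ that these draws involve.
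\item[\textbf{(iii)}] Verify \eqref{lambda} by decomposing vectors in a larger auxiliary space.
\item[\textbf{(iv)}] Apply Theorem~\ref{thm:main}.
\end{itemize}
Step (ii) is a real constraint. For a nonlinear $U$ there is no coarse matrix to precompute, so a draw costs as much as the support of its direction.
\end{remark}

\section{Samplers for three models}\label{sec:models}
\subsection{Preliminaries and multilevel spaces}
Let $L=2^J$ with $J\ge2$. We consider functions on the box $\{0,\dots,L\}^d$ that vanish on its boundary, and functions on the torus $(\Z/L\Z)^d$. For $\tau\ge0$, put
\[
\|v\|_{1,\tau}^2=\sum_e(v_{e^+}-v_{e^-})^2+\tau\sum_zv_z^2,
\]
with sums over nearest neighbor edges and over sites. The symbols $\lesssim$ and $\simeq$ hide constants that depend only on $d$.

For $0\le j<J$ and a site $z\in2^j\Z^d$, interior in the case of the box, define the hat function
\[
\phi_{j,z}(y)=\prod_{k=1}^d\big(1-2^{-j}|y_k-z_k|\big)_+ ,
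\]
with periodic distances on the torus. Its color is $2^{-j}z$ modulo $2$. Let $\mathcal W_{j,c}$ be the span of the hats of level $j$ and color $c$. We denote by $\mathfrak W$ the list of these spaces, to which we add the space of constants in the case of the torus. It has at most $2^dJ+1$ members. Two centers of the same level and color differ by at least $2^{j+1}$ in some coordinate. Consequently,
\begin{equation}\label{disjoint}
\text{each edge meets the support of at most one hat of }\mathcal W_{j,c}.
\end{equation}
The next lemma is classical \cite{BPX90,Oswald94,BPV00}.

\begin{lemma}[Multilevel decomposition]\label{lem:bpx}
Every $v$ is a sum $\sum_{\mathcal W\in\mathfrak W}v_{\mathcal W}$, with $v_{\mathcal W}\in\mathcal W$, such that
\[
\sum_{\mathcal W}\|v_{\mathcal W}\|_{1,\tau}^2\lesssim\|v\|_{1,\tau}^2\qquad\forall\tau\ge0.
\]
\end{lemma}
\begin{proof}
Identify $v$ with its multilinear interpolant. Then $\|v\|_{1,\tau}^2\simeq\|\nabla v\|^2+\tau\|v\|^2$, with $L^2$ norms on the right. Let $Q_j$ be the $L^2$ projection onto the span of the hats of level $j$. Let $Q_J$ be zero on the box and the mean value on the torus. Put $v_j=(Q_j-Q_{j+1})v$ for $j<J$ and $v_J=Q_Jv$. Orthogonality and the multilevel norm equivalence \cite{Oswald94} give
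\[
\sum_{j\le J}\|v_j\|^2=\|v\|^2,\qquad\sum_{j<J}4^{-j}\|v_j\|^2\lesssim\|\nabla v\|^2.
\]
For $j<J$, split $v_j=\sum_cv_{j,c}$ by color. The inverse inequality and the $L^2$ stability of the nodal basis give $\sum_c\|v_{j,c}\|_{1,\tau}^2\lesssim(4^{-j}+\tau)\|v_j\|^2$. The constant $v_J$ contributes $\tau\|v_J\|^2$. Summing over $j$ finishes the proof.
\end{proof}

\subsection{Scalar gradient fields on a box}
\subsubsection{The model}
On the box, with $n=(L-1)^d$ unknowns, let
\begin{equation}\label{box}
U(x)=\sum_eV_e(x_{e^+}-x_{e^-})+\sum_zW_z(x_z),\qquad1\le V_e''\le\kappa,\quad\tau\le W_z''\le\kappa\tau .
\end{equation}
Here $\tau\ge0$ is the squared mass, and $\tau=0$ is the massless, critical case. Nonzero boundary values can be absorbed into the $V_e$. Condition \eqref{hess} holds with $\|\cdot\|_A=\|\cdot\|_{1,\tau}$.

\subsubsection{The sampler}
We follow Remark~\ref{rk:steps}.

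\textbf{(i)} The subspaces are the members of $\mathfrak W$. By \eqref{disjoint}, the conditional law on $x+\mathcal W_{j,c}$ is a product over the hats. One step thus picks a level and a color at random and resamples the amplitudes of these hats independently. This is MGMC with multilinear interpolation and heat bath updates.

\textbf{(ii)} Each term of $U$ takes part in at most one draw of a step.

\textbf{(iii)} Lemmas~\ref{lem:bpx} and \ref{lem:asp}, with $\Pi$ the identity, give $\lambda\gtrsim1$.

\textbf{(iv)} Call $M\simeq\log L$ consecutive steps a \emph{cycle}, so that a cycle visits each subspace once on average. Theorem~\ref{thm:main} yields the following.

\begin{theorem}[MGMC for the model \eqref{box}]\label{thm:box}
There is $c>0$, depending only on $d$, such that for all $L$, all $\tau\ge0$ and every initial law $\mu$, the law $\mu_t$ after $t$ cycles satisfies
\[
\KL(\mu_t|\pi)\le e^{-ct/\kappa}\,\KL(\mu|\pi).
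\]
\end{theorem}

\begin{remark}[Absence of critical slowing down]
Take $\mu=(1+sf)\pi$ with $f$ bounded and of mean zero, and let $s\to0$. Since $K$ is reversible, we get $\|K^Mf\|_{L^2(\pi)}^2\le e^{-c/\kappa}\|f\|_{L^2(\pi)}^2$. The autocorrelation time of every square integrable observable is therefore $O(\kappa)$ cycles, uniformly in $L$ and $\tau$.
\end{remark}

\subsection{Vector fields with a curl energy}
\subsubsection{The model}
On the torus with $d\ge2$, let $x=(x_1,\dots,x_d)$ be a vector field, viewed as a function on the edges. With forward differences $\partial_k$, its curl is the function $\partial_kx_l-\partial_lx_k$, $k<l$, on the plaquettes. For $\tau>0$, let
\begin{equation}\label{curl}
U(x)=\sum_pV_p\big((\curl x)_p\big)+\sum_eW_e(x_e),\qquad1\le V_p''\le\kappa,\quad\tau\le W_e''\le\kappa\tau .
\end{equation}
This is a massive, noncompact abelian gauge field with anharmonic action. Condition \eqref{hess} holds with $\|x\|_A^2=\|\curl x\|^2+\tau\|x\|^2$. In this subsection $\|\cdot\|$ is the Euclidean norm.

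\subsubsection{The sampler}
We use the auxiliary space of Hiptmair and Xu \cite{HX07}.

\textbf{(i)} Let $\mathcal X$ consist of the pairs $(y,q)$ of a vector field and a scalar field, and put
\[
\Pi(y,q)=y+\nabla q,\qquad\|(y,q)\|_0^2=\sum_{k=1}^d\|y_k\|_{1,\tau}^2+\tau\|q\|_{1,0}^2 .
\]
A subspace $\mathcal X_i$ is obtained by letting one of the $d+1$ components range over a member of $\mathfrak W$ and setting the others to zero. The sampler moves along the $M\simeq\log L$ spaces $\Pi\mathcal X_i$.

\textbf{(ii)} By \eqref{disjoint} and $\curl\nabla q=0$, each term of $U$ again takes part in at most one draw of a step.

\textbf{(iii)} The Fourier transform and Lagrange's identity give
\[
\|\curl y\|^2+\|\nabla^ty\|^2=\sum_k\|y_k\|_{1,0}^2 .
\]
Thus $\beta_1=2$ is admissible in Lemma~\ref{lem:asp}. Given $x$, take the orthogonal decomposition $x=y+\nabla q$ with $\nabla^ty=0$. Then $\|(y,q)\|_0=\|x\|_A$. Applying Lemma~\ref{lem:bpx} to each $y_k$, and with $\tau=0$ to $q$, we find $\beta_0\lesssim1$.

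\textbf{(iv)} With cycles defined as before, we obtain the following.

\begin{theorem}[MGMC for the model \eqref{curl}]\label{thm:curl}
The estimate of Theorem~\ref{thm:box} holds for this sampler, for all $L$ and all $\tau>0$.
\end{theorem}

\subsection{Gradient fields on an arbitrary graph}\label{sec:graph}
\subsubsection{The model}
We return to \eqref{model} on a connected graph with vertices $0,1,\dots,n$, where $n\ge2$, and with $m$ edges. The vertex $0$ is grounded, so that all functions vanish there. Mass terms and boundary conditions are edges to the ground. Condition \eqref{hess} holds with
\[
\|v\|_A^2=\sum_ew_e(v_{e^+}-v_{e^-})^2 .
\]
We put $\omega=w_{\max}/w_{\min}$. Summing differences along a path to the ground gives
\begin{equation}\label{path}
v_z^2\le n\,w_{\min}^{-1}\|v\|_A^2\qquad\text{for every vertex }z.
\end{equation}
We write $P[\xi]$ for the $A$-orthogonal projection onto the span of $\xi$, with $P[0]=0$.

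\subsubsection{Harmonic hat functions and their localization}
Let $z\in T\subset\{1,\dots,n\}$. Define $\varphi_z^T$ to be $1$ at $z$, zero on $T\setminus\{z\}$, and harmonic elsewhere, that is, $(A\varphi_z^T)_y=0$ for $y\notin T$. This function is $A$-orthogonal to every function that vanishes on $T$. By the maximum principle, $\varphi_z^T\ge0$ and $\sum_{z\in T}\varphi_z^T\le1$. It follows that the numbers $S_{zz'}=(\varphi_z^T,\varphi_{z'}^T)_A=(A\varphi_{z'}^T)_z$ satisfy
\begin{equation}\label{schur}
S_{zz'}\le0\quad(z\ne z'),\qquad\sum_{z'\in T\setminus\{z\}}|S_{zz'}|\le S_{zz}.
\end{equation}
Let $h_n=\sum_{i\le n}1/i$. A \emph{random coarse set} $T$ is obtained by drawing $i\in\{1,\dots,n\}$ with probability $1/(ih_n)$, and then a uniformly random set of $i$ ungrounded vertices.

\begin{lemma}[Random coarse sets]\label{lem:hats}
For every $u$,
\[
\E\sum_{z\in T}\|P[\varphi_z^T]u\|_A^2=h_n^{-1}\|u\|_A^2 .
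\]
\end{lemma}
\begin{proof}
Order the ungrounded vertices uniformly at random as $z_1,\dots,z_n$, and let $T_i=\{z_1,\dots,z_i\}$. For $i<j$ the function $\varphi_{z_j}^{T_j}$ vanishes on $T_i$, so it is $A$-orthogonal to $\varphi_{z_i}^{T_i}$. These $n$ functions thus form an $A$-orthogonal basis. Given $T_i$, the vertex $z_i$ is uniform in $T_i$. Taking expectations in Parseval's identity gives
\[
\|u\|_A^2=\sum_{i=1}^n\frac1i\,\E\sum_{z\in T_i}\|P[\varphi_z^{T_i}]u\|_A^2 .\qedhere
\]
\end{proof}

The functions $\varphi_z^T$ may have global support, so they are too expensive to use directly. The next lemma gives disjoint supports to those indexed by a subset $G\subset T$. The error is small when $G$ is sparse in $T$. Put
\[
b=\lceil\log_2n\rceil,\qquad\eta=\frac1{24nh_n}\le2^{-b},\qquad s_z(G)=\sum_{z'\in G\setminus\{z\}}|S_{zz'}| .
\]

\begin{lemma}[Localization]\label{lem:local}
Given $\emptyset\ne G\subset T$, one can compute in expected time $O(m\log^4n\log(m\omega))$ functions $\psi_z^G$, $z\in G$, that have pairwise disjoint supports and always satisfy
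\begin{equation}\label{locerr}
\|\psi_z^G-\varphi_z^T\|_A^2\le6\big(s_z(G)+\eta S_{zz}\big).
\end{equation}
\end{lemma}
\begin{proof}
We drop the superscript $T$. Give the ungrounded vertices distinct labels $\sigma(z)\in\{-1,1\}^b$. For $r=1,\dots,b$, the function $f_r=\sum_{z\in G}\sigma_r(z)\varphi_z$ solves one Dirichlet problem. Compute an approximation $\tilde f_r$ with error at most $\eta$ at every vertex, and put
\[
\Omega_z=\{z\}\cup\{y\notin T\cup\{0\}:\ \sigma_r(z)\tilde f_r(y)>0\text{ for all }r\},\qquad z\in G.
\]
These sets are disjoint because the labels are distinct. Let $\psi_z$ minimize $\|\cdot\|_A$ among the functions that are supported in $\Omega_z$ and equal $1$ at $z$.

To estimate its energy, consider
\[
g=\varphi_z-\sum_{z'\in G\setminus\{z\}}\varphi_{z'},\qquad g_\eta=\frac{(g-\eta)_+}{1-\eta}.
\]
Since $\sigma_r(z)f_r\ge g$ for every $r$, the function $g_\eta$ is supported in $\Omega_z$. It agrees with $\varphi_z$ on $T$, and so it competes with $\psi_z$. The map $t\mapsto(t-\eta)_+$ is nondecreasing and $1$-Lipschitz and vanishes at $0$. Comparing edge by edge, and then using that $g$ is harmonic outside $T$, we get
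\[
(1-\eta)\|g_\eta\|_A^2\le(g,g_\eta)_A=(g,\varphi_z)_A=S_{zz}+s_z(G).
\]
As $\psi_z-\varphi_z$ vanishes on $T$,
\[
\|\psi_z-\varphi_z\|_A^2=\|\psi_z\|_A^2-S_{zz}\le\frac{s_z(G)+\eta S_{zz}}{1-\eta}\le2\big(s_z(G)+\eta S_{zz}\big).
\]
We take for $\psi_z^G$ an approximation of $\psi_z$, supported in $\Omega_z$, with $\|\psi_z^G-\psi_z\|_A^2\le\eta S_{zz}$. Then \eqref{locerr} holds.

It remains to bound the cost. The problems for the $\psi_z$ together form one block diagonal system with $O(m)$ nonzero entries. We therefore solve $b+1$ systems, each a grounded Laplacian whose blocks are principal submatrices of $A$. By \eqref{path}, their eigenvalues lie between $w_{\min}/n^2$ and $2mw_{\max}$, and $S_{zz}\ge w_{\min}/n$. A residual of Euclidean norm at most $\eta w_{\min}/n^2$ thus certifies both of the required accuracies.

The solver of Kyng and Sachdeva \cite[Theorems 1.1 and 1.2]{KS16} reduces the energy norm of the error by a factor $\delta$ in expected time $O(m\log^3n\log(1/\delta))$, with probability at least $1/2$. We need $\log(1/\delta)=O(\log(m\omega))$, and we repeat the solve until the residual test is passed.
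\end{proof}

\subsubsection{The sampler}
We again follow Remark~\ref{rk:steps}.

\textbf{(i)} The directions are generated in \emph{batches}. To make one batch, draw a random coarse set $T$ and order it uniformly at random. For $0\le k\le b$, let $G_k$ consist of its first $\lceil2^{-k}|T|\rceil$ elements. Thus $G_0=T$, and $G_b$ is a single vertex. With one independent run of Lemma~\ref{lem:local} for each $k$, define
\[
\xi_{z,0}=\psi_z^{G_0},\qquad\xi_{z,k}=\psi_z^{G_k}-\psi_z^{G_{k-1}}\quad(k\ge1),\qquad z\in G_k .
\]
Finally, draw $k$ uniformly from $\{0,\dots,b\}$. The batch consists of the vectors $\xi_{z,k}$, $z\in G_k$, so at most two of the runs have to be carried out. We associate with it the operator
\[
Y=\sum_{z\in G_k}P[\xi_{z,k}] .
\]

\textbf{(ii)} Each vertex lies in the support of at most two vectors of a batch, and each edge meets at most four supports. By the Cauchy--Schwarz inequality, $\|P[\xi]u\|_A^2$ is at most the energy of $u$ on the edges that meet the support of $\xi$. Hence
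\begin{equation}\label{upper}
0\le(Yu,u)_A\le4\|u\|_A^2 .
\end{equation}

\textbf{(iii)} The auxiliary space now has one coordinate for every direction that can occur in a batch. We decompose each harmonic hat in it and argue as in Lemma~\ref{lem:asp}.

\begin{lemma}[Lower bound for a batch]\label{lem:batch}
For every $u$,
\[
\E(Yu,u)_A\ge\gamma\|u\|_A^2,\qquad\gamma=\frac1{288\,h_n(b+1)^2}.
\]
\end{lemma}
\begin{proof}
Fix $T$ and $z\in T$. Let $\E_z$ be the expectation given $T$ and given that $z$ comes first in the order. Under this conditioning, any other vertex of $T$ belongs to $G_k$ with probability
\[
\frac{\lceil2^{-k}|T|\rceil-1}{|T|-1}\le2^{-k}.
\]
So $\E_zs_z(G_k)\le2^{-k}S_{zz}$ by \eqref{schur}. Then \eqref{locerr} and $\eta\le2^{-b}$ give $\E_z\|\psi_z^{G_k}-\varphi_z^T\|_A^2\le12\cdot2^{-k}S_{zz}$. By the triangle inequality,
\begin{equation}\label{energy}
\E_z\|\xi_{z,k}\|_A^2\le72\cdot2^{-k}S_{zz},\qquad0\le k\le b .
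\end{equation}
Since $G_b=\{z\}$, telescoping and \eqref{locerr} yield
\[
\varphi_z^T=\sum_{k=0}^b\xi_{z,k}+r_z,\qquad\|r_z\|_A^2\le6\eta S_{zz}.
\]
Take the inner product with $u$, apply $\E_z$, and use $|(u,\xi)_A|=\|P[\xi]u\|_A\|\xi\|_A$. The Cauchy--Schwarz inequality and \eqref{energy} give
\begin{equation}\label{onehat}
\|P[\varphi_z^T]u\|_A^2=\frac{(u,\varphi_z^T)_A^2}{S_{zz}}\le144(b+1)\sum_{k=0}^b2^{-k}\,\E_z\|P[\xi_{z,k}]u\|_A^2+12\eta\|u\|_A^2 .
\end{equation}

Given $T$, the event $z\in G_k$ has probability at least $2^{-k}$. Conditionally on it, the pair $(G_{k-1},G_k)$ is uniform among the nested pairs of the prescribed sizes that contain $z$. The same is true conditionally on $z$ coming first, so $\xi_{z,k}$ has the same law in both cases. (For $k=0$ only $G_0=T$ is involved.) Therefore
\[
2^{-k}\,\E_z\|P[\xi_{z,k}]u\|_A^2\le\E\big[\mathbf 1_{z\in G_k}\|P[\xi_{z,k}]u\|_A^2\;\big|\;T\big].
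\]
Insert this in \eqref{onehat}, sum over $z\in T$ and average over $T$. Lemma~\ref{lem:hats} gives
\[
h_n^{-1}\|u\|_A^2\le144(b+1)^2\,\E(Yu,u)_A+12n\eta\|u\|_A^2 .
\]
Since $12n\eta=1/(2h_n)$, the claim follows.
\end{proof}

\textbf{(iv)} Given $0<\delta<1$, generate $R=\lceil32\gamma^{-1}\log(n/\delta)\rceil$ independent batches. Let $\mathcal V_1,\dots,\mathcal V_M$ be the lines spanned by their nonzero vectors, listed with multiplicity.

\begin{theorem}[A local multilevel sampler for every graph]\label{thm:graph}
These lines depend only on the weighted graph and on the random choices, and they are computed in expected time $O(m\log^7n\log(m\omega)\log(n/\delta))$. Each edge meets the supports of at most $4R$ of them. With probability at least $1-\delta$, condition \eqref{lambda} holds with $\lambda=\gamma R/2$. In that event, for all potentials as in \eqref{model} and every initial law $\mu$,
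\[
\KL(\mu K^t|\pi)\le\exp\Big(-\frac{\gamma R\,t}{2\kappa M}\Big)\KL(\mu|\pi).
\]
\end{theorem}
\begin{proof}
The first two statements follow from Lemma~\ref{lem:local}, step (ii) and $\gamma^{-1}=O(\log^3n)$. For the third we use the matrix Chernoff bound \cite{Tropp12}. It states that if $Y_j$ are independent symmetric $n\times n$ matrices with $0\preceq Y_j\preceq\beta I$ and $\sum_j\E Y_j\succeq\alpha I$, then $\sum_jY_j\succeq\frac\alpha2I$ except with probability $ne^{-\alpha/(8\beta)}$. We apply it to the batch operators in an $A$-orthonormal basis, with $\beta=4$ by \eqref{upper} and $\alpha=\gamma R$ by Lemma~\ref{lem:batch}. The last statement is Theorem~\ref{thm:main}.
\end{proof}

\begin{remark}[A preconditioner]
By \eqref{upper}, the largest eigenvalue of $\sum_iP_i$ is at most $4R$. Every weighted graph therefore has an additive Schwarz preconditioner with one-dimensional subspaces, overlap $O(\log^4n)$ and condition number $O(\log^3n)$.
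\end{remark}

\section{Computational cost}\label{sec:cost}
We count operations on real numbers. Evaluating a potential or its derivative, and drawing a uniform or Gaussian number, each have unit cost. We assume that $\kappa$ and a bound $H\ge U(0)-\min U$ are given. For even potentials one can take $H=0$.

Let $D$ be the diagonal of $A$, and let $\varrho\ge1$ satisfy $D\preceq\varrho A$. One can take $\varrho=L^2$ for \eqref{box} and $\varrho=1+2d/\tau$ for \eqref{curl}. On a general graph, \eqref{path} allows $\varrho=2mn\omega$. We start from the product measure $\mu_0=N(0,(\kappa D)^{-1})$.

\begin{lemma}[Initial entropy and draws along a line]\label{lem:line}
We have $\KL(\mu_0|\pi)\le\mathcal E:=H+n\log(2\kappa\varrho)$. At any step of the chain, an exact draw along a prescribed line needs on average $O(\sqrt\kappa+\log(2+\mathcal E))$ evaluations of the terms of $U$ that vary along this line, and of their derivatives.
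\end{lemma}
\begin{proof}
Let $x_*$ minimize $U$. By \eqref{hess},
\[
\E_{\mu_0}U\le U(0)+\frac n2,\qquad\int e^{-U}\,dx\le e^{-U(x_*)}(2\pi)^{n/2}(\det A)^{-1/2}.
\]
Using the formula for the entropy of a Gaussian, we obtain $\KL(\mu_0|\pi)\le H+\frac12\log\det(\kappa DA^{-1})\le\mathcal E$. The relative entropy does not increase along the chain.

Let $\|\xi\|_A=1$ and $f(t)=U(x+t\xi)$, so that $1\le f''\le\kappa$. The minimizer of $f$ satisfies $|t|\le|f'(0)|$. Bisection finds $t_0$ with $|f'(t_0)|\le1$ in $O(\log(2+\kappa|f'(0)|))$ evaluations. We then use rejection sampling with the Gaussian envelope given by
\[
f(t)\ge f(t_0)+f'(t_0)(t-t_0)+\tfrac12(t-t_0)^2 .
\]
The corresponding upper bound, with $\kappa/2$ in place of $1/2$, shows that each trial is accepted with probability at least $(e\kappa)^{-1/2}$.

Finally, $|f'(0)|\le\kappa\|x-x_*\|_A$. Condition \eqref{hess} gives $\E_\pi\exp(\|x-x_*\|_A^2/4)\le(2\kappa)^{n/2}$. If $\mu$ is the current law, the variational formula for relative entropy gives
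\[
\E_\mu\|x-x_*\|_A^2\le4\KL(\mu|\pi)+2n\log(2\kappa)\le6\mathcal E .
\]
Jensen's inequality now bounds the expected length of the bisection.
\end{proof}

\begin{theorem}[Nearly linear time sampling]\label{thm:time}
Let $0<\varepsilon<1/2$. A random vector whose law is within total variation distance $\varepsilon$ of $\pi$ can be generated in the following expected time.
\begin{itemize}
\item[(a)] For the model \eqref{box}, $O(\kappa^{3/2}n\Lambda^3)$ with $\Lambda=\log(n\kappa(2+H)/\varepsilon)$. The constant depends only on $d$.
\item[(b)] For the model \eqref{model} on any connected weighted graph, $O(m(\Lambda^9+\kappa^{3/2}\Lambda^5))$ with $\Lambda=\log(m\omega\kappa(2+H)/\varepsilon)$. The constant is absolute.
\end{itemize}
\end{theorem}
\begin{proof}
By Pinsker's inequality, a relative entropy of $\varepsilon^2/2$ gives total variation distance at most $\varepsilon/2$. In both cases $\log(2\mathcal E/\varepsilon^2)=O(\Lambda)$, and the factor in Lemma~\ref{lem:line} is $O(\sqrt\kappa\,\Lambda)$.

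For (a), Theorem~\ref{thm:box} requires $O(\kappa\Lambda)$ cycles. Each has $O(\Lambda)$ steps, and each step involves $O(n)$ terms.

For (b), apply Theorem~\ref{thm:graph} with $\delta=\varepsilon/2$, which takes time $O(m\Lambda^9)$. Then run
\[
t=\Big\lceil\frac{2\kappa M}{\gamma R}\log\frac{2\mathcal E}{\varepsilon^2}\Big\rceil
\]
steps. The direction of a step is uniform and independent of the current state, so on average its support meets at most $4mR/M$ edges. This also bounds the number of coordinates to be updated, up to a factor of two. The expected number of edges involved in all steps is $O(m\kappa\gamma^{-1}\Lambda)=O(m\kappa\Lambda^4)$. Multiplying by $O(\sqrt\kappa\,\Lambda)$ gives the stated time. The failure probability $\delta$ adds at most $\varepsilon/2$ to the error.
\end{proof}

The bound in (a) also holds for the model \eqref{curl}, once $\log\log(3+1/\tau)$ is added to $\Lambda$ to account for the initial entropy.

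\begin{remark}[Finite element fields]
The proof of (b) uses only \eqref{hess} and the sparsity of $U$. It applies to any sum of $O(m)$ terms, each depending on a bounded number of variables, whose Hessian satisfies \eqref{hess} for a given graph Laplacian $A$. An example is the piecewise linear discretization of $\int a(y)F(\nabla u)\,dy$, with Dirichlet conditions, on a shape-regular mesh of any domain. Here $I\preceq\nabla^2F\preceq\kappa I$ and $a>0$ is elementwise constant. The contrast of $a$ enters only through $\log\omega$.
\end{remark}

\section{Conclusion}\label{sec:conclusion}
The stable decompositions that give uniform auxiliary space preconditioners also give uniform entropy contraction for Gibbs samplers with uniformly convex, smooth energies. As a result, randomly ordered multigrid Monte Carlo has no critical slowing down for non-Gaussian gradient fields on lattices, and such fields can be sampled in nearly linear time on every graph. The logarithmic powers have not been optimized, and the samplers have not been tested numerically. Deterministic cycles, and potentials that are nonconvex or have unbounded curvature, remain to be treated.

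\end{document}
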